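\documentclass[leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[GOE statistics on closed surfaces]{GOE spacing statistics for smooth metrics on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An old problem in quantum chaos is to exhibit a closed Riemannian manifold whose Laplace eigenvalues have the local statistics of the Gaussian orthogonal ensemble (GOE). We solve it for spacings measured against the local mean spacing, up to an arbitrarily small proportion of the spectrum. On every closed surface and for every $\varepsilon>0$, we construct a $C^\infty$ metric whose spacing ratios of all orders follow the GOE law in the high-energy limit, with error at most $\varepsilon$. The proof uses a hierarchy of sparse perturbations of round spheres, each of which becomes almost invisible at high frequencies.
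\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a closed connected surface with a smooth Riemannian metric $g$. The operator $-\Delta_g$ has eigenvalues $0=\lambda_1<\lambda_2\le\dots$, and Weyl's law states that $\lambda_n\sim 4\pi n/\operatorname{area}(M,g)$. A basic question is how the spacings $\lambda_{i+1}-\lambda_i$ fluctuate around their local mean. To avoid a choice of normalisation, one often studies the ratios
\begin{equation}\label{EqRatio}
\frac{\lambda_{i+2}-\lambda_{i+1}}{\lambda_{i+1}-\lambda_i},
\end{equation}
see e.g.\ \cite{OH,ABGR}. The conjecture of Bohigas, Giannoni and Schmit \cite{BGS} predicts that, for a typical metric with chaotic geodesic flow, such quantities are distributed as for a large GOE matrix. No case of it has been proved, cf.\ \cite{Ru}. To our knowledge, it has remained open whether any smooth metric, chaotic or not, has GOE spacing statistics on even a positive proportion of its spectrum.

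A first piece of evidence is the theorem of Colin de Verdi\`ere \cite{CdV}, by which finitely many simple eigenvalues can be prescribed. The metric depends on their number, so this says nothing about the high-energy limit. More recently, GOE fluctuations have been established for ensembles, namely hyperbolic surfaces of large genus \cite{Ru}, random covers \cite{Na}, and random semiclassical perturbations of Anosov systems \cite{Mo}. These results concern smoothed counting functions and do not resolve individual spacings. At the scale of spacings, GOE statistics are known for many sequences of random matrices, including discrete Schr\"odinger operators with weak disorder \cite{VV,An}. An effective method for such results is to isolate an independent GOE summand, see e.g.\ \cite{Jo,ESY,LY}.

For a fixed smooth metric, this method meets a serious obstacle. Consider e.g.\ the round sphere, where $\ell(\ell+1)$ has multiplicity $2\ell+1$. A random conformal factor with frequencies up to $2\ell$ does produce a GOE summand in this eigenspace. Smoothness, however, forces this summand to be smaller than every power of $\ell$. The low frequencies of the conformal factor act through their averages over geodesics, as in Weinstein's theory of clusters \cite{We}, and their effect does not decay with $\ell$. The perturbation that creates randomness at one scale thus overwhelms the randomness at all higher scales.

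In this paper, we overcome this obstacle in two steps. First, we concentrate each layer of the perturbation on many tiny discs. At long wavelengths the layer acts like white noise. At short wavelengths most spherical harmonics avoid it, so that a much weaker layer can take over. Second, we cannot analyse the transition between these two regimes, and so we glue many spheres together and let only one of them be in transition at any frequency.

In Section \ref{SecMain} we state the main theorem and deduce it from a result on the eigenvalue clusters of a random metric. Section \ref{SecAppl} gives applications to nearest neighbour spacings, geodesic flows and nearly round spheres. The result on clusters is proved in Section \ref{SecProof}.

\subsection{Further notation}
For matrices, $\|\cdot\|_\infty$ and $\|\cdot\|_2$ are the operator norm and the Hilbert-Schmidt norm. For functions, $\|\cdot\|_\infty$ and $\|\cdot\|$ are the supremum norm and the $L^2$ norm. Eigenvalues are listed in increasing order. Let $\sigma$ be the uniform probability measure on the unit sphere, and let $\HH_\ell\subseteq L^2(\sigma)$ be the space of real spherical harmonics of degree $\ell$. The letter $C$ denotes an absolute constant, which may change from line to line. Constants implied by $\lesssim$ and $O(\cdot)$ may depend on all fixed parameters and, in almost sure statements, on the realisation.

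A GOE matrix is a symmetric $N\times N$ matrix $W$ whose upper triangular entries are independent centered Gaussians with $\E W_{il}^2=(1+\delta_{il})/N$. If $z_1<\dots<z_N$ are its eigenvalues and $i/N\to1/2$, then
\begin{equation}\label{EqSine}
\frac N\pi(z_{i+1}-z_i,\dots,z_{i+k}-z_{i+k-1})\xrightarrow{\ d\ }(G_1,\dots,G_k),
\end{equation}
where $G_1,G_2,\dots>0$ are the consecutive spacings of the $\mathrm{Sine}_1$ process, see \cite{Me}, and \cite{EY} for independence of the index. The law of $G_1$ is the Gaudin-Mehta law, and $(G_1+\dots+G_k)/k\to1$ in probability.

\section{Main results}\label{SecMain}

\subsection{GOE statistics for a smooth metric}
We first introduce the observables, which include all bounded continuous functions of finitely many consecutive ratios \eqref{EqRatio}, up to normalisation.

\begin{definition}
A \emph{statistic} is a continuous function $F:(0,\infty)^k\to[-1,1]$, $k\ge2$, such that $F(rs)=F(s)$ for all $r>0$. It is \emph{regular} if it is $C^1$ and the functions $s_l\partial_lF(s)$ are bounded. We set $\langle F\rangle=\E F(G_1,\dots,G_k)$. For a non-decreasing sequence $y$, we write
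\[
F_i(y)=F(y_{i+1}-y_i,\dots,y_{i+k}-y_{i+k-1}),
\]
with $F_i(y)=0$ if one of these differences vanishes.
\end{definition}

\begin{thm}\label{ThmMain}
Let $M$ be a closed connected surface and let $\varepsilon>0$. Then there is a $C^\infty$ Riemannian metric on $M$ whose Laplace spectrum $\lambda=(\lambda_i)$ satisfies
\begin{equation}\label{EqMain}
\limsup_{n\to\infty}\Big|\frac1n\sum_{i\le n}F_i(\lambda)-\langle F\rangle\Big|\le\varepsilon
\end{equation}
for every statistic $F$.
\end{thm}

\begin{remark}
One metric works for all $F$ and all $k$, and the limit runs through all integers $n$.
\end{remark}

\begin{remark}
Theorem \ref{ThmMain} has three limitations. We do not reach $\varepsilon=0$. The eigenvalues that we control lie in very narrow clusters of about $\sqrt{\lambda_i}$ levels, so the local mean spacing cannot be replaced by the one in Weyl's law. Finally, the geodesic flow is far from chaotic (see Corollary \ref{CorFlow}), so this is not a case of the conjecture in \cite{BGS}.
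\end{remark}

\subsection{Clusters of a random metric}\label{SecConstr}
Fix a small $\delta>0$ and let $K=\lceil1/\delta\rceil$. For $a=1,\dots,K$, let $\Sp_a$ be the round sphere of curvature $\kappa_a=1+a\sqrt2/(2K)$. We identify it with the unit sphere by dilation, and measure distances on it by angles. Its eigenvalues $E_{a,\ell}=\kappa_a\ell(\ell+1)$ satisfy
\begin{equation}\label{EqSep}
|E_{a,\ell}-E_{a',\ell'}|\gtrsim\ell^{-2}\qquad\text{for }\ell\ge1\text{ and }(a',\ell')\ne(a,\ell).
\end{equation}
Indeed, $2K$ times this difference is a non-zero element of $\mathbb Z[\sqrt2]$ whose conjugate is $O(\ell^2+\ell'^2)$.

Let $d$ be the distance to the south pole. Choose a smooth metric $g_0$ on $M$ that contains disjoint isometric copies of the discs $\{d\ge\delta\}\subseteq\Sp_a$, $a\le K$, and gives their complement area at most $\delta$. To obtain it, extend the metrics of the discs arbitrarily, and then multiply by a factor that equals one on the discs and is small outside a thin neighbourhood of them. Let $\Delta_0$ and $dA$ be the Laplacian and the area measure of $g_0$. Fix a smooth function $\chi:M\to[0,1]$ that vanishes on the $K$ sets $\{d\ge5\delta\}$ and equals one outside the $K$ sets $\{d>4\delta\}$.

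For $j\ge1$, set
\[
L_j=2^{32^j},\qquad n_j=L_j^{16},\qquad w_j=n_j^{-j}.
\]
The $j$-th layer lives on the sphere $\Sp_a$ with $a\equiv j \pmod K$. Using a uniform grid in height and longitude, divide its northern hemisphere into $n_j$ cells of equal area and diameter at most $Cn_j^{-1/4}$. Let $X_j$ contain one point from each cell. For $x\in X_j$, let $\beta_{j,x}\ge0$ be a smooth bump supported in the disc of radius $n_j^{-2}$ around $x$, with $\int\beta_{j,x}\,d\sigma=1$ and $\|\beta_{j,x}\|_{C^m}\lesssim n_j^{2m+4}$ for each $m$. Let $\gamma_{j,x}$ be standard Gaussians and let $t$ be uniform on $[1,2]$, all independent. We define
\begin{equation}\label{EqMetric}
\begin{gathered}
\xi_j=\frac1{\sqrt{n_j}}\sum_{x\in X_j}\gamma_{j,x}\beta_{j,x},\qquad \phi=\sum_{j\ge j_0}w_j\xi_j,\\
\rho=1+\phi+t(\phi^2+\chi),\qquad g=\rho\, g_0.
\end{gathered}
\end{equation}
Almost surely $\max_x|\gamma_{j,x}|\lesssim\sqrt{n_j}$, and hence
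\begin{equation}\label{EqSmooth}
\|\xi_j\|_{C^m}\lesssim n_j^{2m+5}\qquad\text{for each }m\ge0.
\end{equation}
Thus $\phi\in C^\infty(M)$. Since $\rho\ge3/4$, $g$ is a smooth metric. The bound \eqref{EqSmooth} also holds in expectation, so we can fix $j_0$ such that
\begin{equation}\label{Eqj0}
\sum_{j\ge j_0}n_j^{-1}\le\delta\qquad\text{and}\qquad\mathbb P(\|\phi\|_\infty\le\delta)\ge1/2.
\end{equation}

\begin{definition}
A pair $(a,\ell)$ is \emph{admissible} if $L_{j-K+1}<\ell\le L_j$ for some $j\ge j_0+K$ with $j\equiv a\pmod K$. This $j$ is unique and is called the \emph{active layer}.
\end{definition}

For every large $\ell$, exactly $K-1$ of the pairs $(a,\ell)$ are admissible. The active layer satisfies
\begin{equation}\label{EqAdm}
\ell^{16}\le n_j\le\ell^{32^K},\qquad n_{j'}\le\sqrt\ell\quad\text{for all layers $j'<j$ on }\Sp_a.
\end{equation}

\begin{thm}\label{ThmCluster}
Let $F$ be a regular statistic and let $\lambda$ be the spectrum of the metric \eqref{EqMetric}. Almost surely, for all admissible pairs $(a,\ell)$ with $\ell$ outside a set of density zero, there is an interval $I_{a,\ell}\subseteq\mathbb N$ such that
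\[
|I_{a,\ell}|\ge(1-C\delta)(2\ell+1),\qquad\max_{i\in I_{a,\ell}}|\lambda_i-E_{a,\ell}|\le\ell^{-3},
\]
and
\[
\Big|\sum_{i\in I_{a,\ell}}\big(F_i(\lambda)-\langle F\rangle\big)\Big|\le C\delta|I_{a,\ell}|.
\]
\end{thm}

Theorem \ref{ThmMain} follows by counting.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Call a statistic compact if its support is compact modulo scaling. Choose a countable family of regular statistics that approximates every compact statistic uniformly. Fix a realisation with $\|\phi\|_\infty\le\delta$ for which Theorem \ref{ThmCluster} holds for all members $F$ of this family.

Put $\mathcal K=\sum_a1/\kappa_a\ge1/(2\delta)$. The area of $g$ is at most $(1+C\delta)4\pi\mathcal K$, so Weyl's law gives $n\le(1+C\delta)\mathcal K\lambda_n$ for large $n$. The sum of $2\ell+1$ over all pairs with $E_{a,\ell}\le\lambda_n-1$ is $(1+o(1))\mathcal K\lambda_n$. Pairs that are not admissible contribute at most $(1+o(1))\lambda_n\le3\delta\mathcal K\lambda_n$ to this sum, and the exceptional values of $\ell$ contribute $o(\lambda_n)$. By \eqref{EqSep}, the intervals $I_{a,\ell}$ with large $\ell$ are disjoint. Those contained in $\{1,\dots,n\}$ therefore cover all but $C\delta n$ of its elements. Hence \eqref{EqMain} holds with $C\delta$ in place of $\varepsilon$ for our family, and thus for all compact statistics.

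For a general statistic $F$, take a compact statistic $\zeta\ge0$ with $\langle\zeta\rangle\ge1-\delta$. We apply the above to $F\zeta$ and $\zeta$, and use $|F-F\zeta|\le1-\zeta$. This again gives the bound $C\delta$, and it remains to choose $\delta$ small.
\end{proof}

\section{Applications}\label{SecAppl}

\subsection{Nearest neighbour spacings}
Since $\varepsilon$ does not depend on $k$, we may normalise each spacing by the mean of many neighbouring ones.

\begin{corollary}
For the metric in Theorem \ref{ThmMain} and every continuous $f:(0,\infty)\to[-1,1]$, we have
\[
\limsup_{k\to\infty}\limsup_{n\to\infty}\Big|\frac1n\sum_{i\le n}f\Big(\frac{\lambda_{i+1}-\lambda_i}{(\lambda_{i+k}-\lambda_i)/k}\Big)-\E f(G_1)\Big|\le\varepsilon,
\]
where a term is read as zero unless $\lambda_i,\dots,\lambda_{i+k}$ are distinct.
\end{corollary}

\begin{proof}
For $F(s)=f(ks_1/(s_1+\dots+s_k))$ we have $\langle F\rangle\to\E f(G_1)$ as $k\to\infty$.
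\end{proof}

\subsection{GOE statistics without chaos}
The ratios \eqref{EqRatio} are widely used as a test for chaos. The next result shows that this test can fail for smooth metrics.

\begin{corollary}\label{CorFlow}
The metric in Theorem \ref{ThmMain} can be chosen such that the closed geodesics have normalised Liouville measure at least $1-\varepsilon$.
\end{corollary}

\begin{proof}
A disc of radius $r$ meets a proportion at most $r$ of all great circles. By \eqref{Eqj0}, all but a proportion $6\delta$ of the great circles of $\Sp_a$ avoid the cap $\{d\le5\delta\}$ and the supports of all bumps. Along these circles $\rho=1$ and $\nabla\rho=0$, so they are geodesics of $g$. The claim follows from the area bound in the proof of Theorem \ref{ThmMain}.
\end{proof}

If a subsequence of energies suffices, then no gluing is needed.

\begin{corollary}
For every $\varepsilon>0$, every $C^\infty$ neighbourhood of the round metric on the sphere contains a metric for which \eqref{EqMain} holds for all statistics along one sequence of values of $n$.
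\end{corollary}

\begin{proof}
Use a single complete sphere with $\chi=0$, place the even layers on it, omit the odd layers, and take $j_0$ large. For even $j$ and $L_{j-1}<\ell\le L_j$, \eqref{EqAdm} holds. This is the only property of admissible pairs used in Section \ref{SecProof}, which now applies with the cut-off $\theta_a=1$. Repeat the proof of Theorem \ref{ThmMain} with $n$ equal to the number of eigenvalues below $L_j^2$, $j$ even.
\end{proof}

\section{Proof of main theorem}\label{SecProof}

\subsection{Spherical harmonics}
Let $Y(x)\in\mathbb R^{2\ell+1}$ be the vector of values at $x$ of an orthonormal basis of $\HH_\ell$. Then $Y(x)^TY(y)=(2\ell+1)P_\ell(x\cdot y)$, with $P_\ell$ the Legendre polynomial. For a real symmetric matrix $B$, put $f_B(x)=Y(x)^TBY(x)$. The first lemma is the source of the GOE summand.

\begin{lemma}\label{LemProd}
For all $\ell\ge1$ and all real symmetric $B$, we have
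\[
\tfrac14\|B\|_2^2\le\int f_B^2\,d\sigma\le(2\ell+1)\|B\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the map $B\mapsto f_B$. Then $\mathcal T\mathcal T^*$ has kernel $(2\ell+1)^2P_\ell(x\cdot y)^2$. By the Funk-Hecke formula and Adams' formula \cite{Ad}, it acts on $\HH_{2m}$, $0\le m\le\ell$, as multiplication by
\[
\frac{(2\ell+1)^2}2\int_{-1}^1P_\ell^2P_{2m}=\frac{(2\ell+1)^2}{2\ell+2m+1}\,\frac{b_m^2b_{\ell-m}}{b_{\ell+m}},\qquad b_m=4^{-m}\binom{2m}m.
\]
The left-hand side is at most $2\ell+1$, because $|P_{2m}|\le1$. The right-hand side is at least $1/4$, because $(b_m)$ decreases and $b_\ell^2\ge1/(4\ell)$. These spaces have total dimension $(\ell+1)(2\ell+1)$, which is the dimension of the domain of $\mathcal T$. We have therefore found all eigenvalues of $\mathcal T^*\mathcal T$.
\end{proof}

The second lemma shows that most harmonics avoid a small disc.

\begin{lemma}\label{LemDisc}
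For every disc of radius $r$, there is a subspace of $\HH_\ell$ of codimension at most $C(\ell r+\ell^{1/4})$ whose elements satisfy $|h|\le\exp(-\ell^{1/4})\|h\|_\infty$ on the disc.
\end{lemma}

\begin{proof}
Let $p=\lceil e^2\ell r+\ell^{1/4}\rceil$, and take the span of the harmonics of azimuthal order at least $p$ around the centre. Its elements vanish to order $p$ at the centre. On a great circle through the centre, $h$ is a trigonometric polynomial of degree at most $\ell$. Taylor's formula and Bernstein's inequality give $|h|\le\|h\|_\infty(\ell r)^p/p!\le e^{-p}\|h\|_\infty$ on the disc.
\end{proof}

\subsection{Separation of a cluster}
Fix an admissible pair $(a,\ell)$ with active layer $j$, and abbreviate
\[
E=E_{a,\ell},\qquad w=w_j,\qquad\xi=\xi_j,\qquad\tau=wn_j^{12}.
\]
We call a quantity \emph{negligible} if it is $O(\ell^{-p})$ for every $p$. By \eqref{EqAdm}, $j$ is of order $\log\log\ell$. Hence $w$ and $\tau$ are negligible, while $\log(1/w)\lesssim\log^2\ell$.

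We compare $g$ with the metric in which the active layer is removed. Set
\[
\psi=\phi-w\xi,\qquad\Phi=\psi^2+\chi,\qquad\rho'=1+\psi+t\Phi,\qquad\LL=-(\rho')^{-1}\Delta_0.
\]
Note that $3/4\le\rho'\lesssim1$. The operator $\LL$ is self-adjoint on $L^2(\rho'dA)$. Let $\nu_1,\dots,\nu_N$ be its eigenvalues in $[E-\tau,E+\tau]$, with real orthonormal eigenfunctions $u_1,\dots,u_N$. For $a'\le K$, let $\theta_{a'}$ be a smooth cut-off on $\Sp_{a'}$ that vanishes on $\{d\le2\delta\}$ and equals one on $\{d\ge3\delta\}$. Let $h_i$ be the orthogonal projection of $(4\pi/\kappa_a)^{1/2}\theta_au_i$ onto $\HH_\ell$. We choose these objects measurably with respect to the $\sigma$-algebra $\mathcal F$ generated by $t$ and the layers other than $j$. In particular, they are independent of $\xi$. Finally, let
\[
Q=\Big(\int\xi h_ih_l\,d\sigma\Big)_{i,l\le N}.
\]

\begin{lemma}\label{LemCluster}
Almost surely, the following holds for all admissible pairs with $\ell$ large enough.
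\begin{enumerate}
\item[(i)] At least $(1-C\delta)(2\ell+1)$ of the $\nu_i$ satisfy $|\nu_i-E|\le w$.
\item[(ii)] The Gram matrix of $h_1,\dots,h_N$ in $L^2(\sigma)$ has its spectrum in $[1/2,2]$. In particular, $N\le2\ell+1$.
\item[(iii)] The differences $w^{-1}\int(\rho-\rho')u_iu_l\,dA-Q_{il}$ are negligible, uniformly in $i$ and $l$.
\end{enumerate}
\end{lemma}

For (ii) and (iii), we have to exclude eigenfunctions that live elsewhere on $M$ and whose eigenvalues are close to $E$ by accident. This is the purpose of the parameter $t$, over which we average in the manner of Wegner \cite{Weg} and Hassell \cite{Ha}.

\begin{proof}
We use the following consequence of Caccioppoli's inequality. If $|\Delta_0u|\lesssim\ell^2|u|$ on the annulus $U=\{\delta<d<4\delta\}\subseteq\Sp_{a'}$, then
\begin{equation}\label{EqCacc}
\|[\Delta_0,\theta_{a'}]u\|\l\l\mkern-0mu\lesssim\ell\|u\|_{L^2(U)}.
\end{equation}

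Apply Lemma \ref{LemDisc} to the cap $\{d\le5\delta\}$ and to the discs of all layers $j'<j$ on $\Sp_a$. By \eqref{Eqj0} and \eqref{EqAdm}, the intersection $Z\subseteq\HH_\ell$ of the resulting subspaces has codimension at most
\[
C(\delta\ell+\ell^{1/4})+C\sum_{j'}n_{j'}(\ell n_{j'}^{-2}+\ell^{1/4})\le C(\delta\ell+\ell^{3/4}).
\]
For $h\in Z$, we regard $v=\theta_ah$ as a function on $M$. Then
\[
\rho'(\LL-E)v=-[\Delta_0,\theta_a]h-E(\rho'-1)\theta_ah.
\]
On the cap and on the discs we have $|h|\lesssim\sqrt\ell\exp(-\ell^{1/4})\|h\|$. On the rest of $\Sp_a$ only layers $j'>j$ contribute to $\rho'$, so that $|\rho'-1|\lesssim\sum_{j'>j}w_{j'}n_{j'}^5\lesssim w^2$ by \eqref{EqSmooth}. Together with \eqref{EqCacc}, this gives $\|h\|\lesssim\|v\|$ and
\[
\|(\LL-E)v\|\lesssim\ell^3\big(\exp(-\ell^{1/4})+w^2\big)\|v\|=o(w)\|v\|.
\]
By the min-max principle for $(\LL-E)^2$, at least $\dim Z$ eigenvalues of $\LL$ lie within $w$ of $E$. This proves (i).

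Next, fix all Gaussian variables and set $S(t)=\sum_{i\le N}\int\Phi u_i^2\,dA$. By Rellich's theorem, the eigenvalues and eigenfunctions of $\LL$ can be arranged into analytic branches $\nu(t)$, $u(t)$, and
\[
\frac{d}{dt}\nu=-\nu\int\Phi u^2\,dA\le0.
\]
By monotonicity, each branch contributes at most $2\tau/(E-\tau)$ to $\int_1^2S(t)\,dt$. Since $\rho'\lesssim1$, Weyl's law for $g_0$ shows that only $O(E)$ branches meet $[E-\tau,E+\tau]$. Hence $N\lesssim\ell^2$ and $\int_1^2S(t)\,dt\lesssim\tau$. As $\sqrt\tau$ is summable over all admissible pairs, the Borel-Cantelli lemma and Fubini's theorem show that almost surely $S\le\sqrt\tau$ for all large $\ell$. Thus $S$ is negligible.

We have $(\rho'-1)^2\lesssim\Phi$. It follows that the $L^2$ norms of $(\rho'-1)u_i$, of $\psi u_i$, and of the restriction of $u_i$ to $\{\chi=1\}$ are negligible. So is the norm of
\[
(\Delta_0+E)u_i=(E-\nu_i)u_i-\nu_i(\rho'-1)u_i.
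\]
By \eqref{EqCacc}, $\|(\Delta_0+E)\theta_{a'}u_i\|$ is negligible for every $a'$. Now expand $\theta_{a'}u_i$ in spherical harmonics on $\Sp_{a'}$ and use \eqref{EqSep}. We find that $\|\theta_{a'}u_i\|$ is negligible for $a'\ne a$, and that $\|(4\pi/\kappa_a)^{1/2}\theta_au_i-h_i\|$ is negligible. Since $1-\sum_{a'}\theta_{a'}$ is supported in $\{\chi=1\}$, the norm $\|u_i-\theta_au_i\|$ is negligible too. Therefore the Gram matrix of the $h_i$ differs from the identity by negligible entries. As $N\lesssim\ell^2$, this proves (ii).

Finally, $\rho-\rho'=w\xi+t(2w\psi\xi+w^2\xi^2)$, where $\|\xi\|_\infty\lesssim n_j^5$ is bounded by a power of $\ell$. Claim (iii) follows from the estimates in the previous paragraph.
\end{proof}

From now on we assume that $\delta$ is so small that (i) implies $N\ge\ell$. Put
\begin{equation}\label{EqH}
s=\frac{Ew\sqrt N}8,\qquad D=\operatorname{diag}\Big(\frac{\nu_i-E}s\Big),\qquad H=D-\frac8{\sqrt N}Q.
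\end{equation}
The next lemma shows that $H$ describes the spectrum of $g$ with an error far below the level spacing. It is a quadratic residual bound of the type in \cite{Ma}, and it needs no gap at the edges of the window $[E-\tau,E+\tau]$.

\begin{lemma}\label{LemTransfer}
Let $x_1,\dots,x_N$ be the eigenvalues of $H$. Almost surely, for all admissible pairs with $\ell$ large enough, there is an integer $i_0$ such that
\[
\Big|\frac{\lambda_{i_0+i}-E}s-x_i\Big|\le N^{-2}\qquad\text{whenever }|x_i|\le\ell.
\]
\end{lemma}

\begin{proof}
Let $f=(\rho-\rho')/\rho'$, so that $\|f\|_\infty\lesssim wn_j^5$ and $E\|f\|_\infty=o(\tau)$. In two dimensions we have $\Delta_g=\rho^{-1}\Delta_0$. The number of $\lambda_i<E+z$ is thus the number of negative eigenvalues of
\[
\LL-(E+z)(1+f).
\]
Let $|z|\le\tau/4$, and write this operator in block form with respect to the orthogonal projection $\Pi$ onto the span of $u_1,\dots,u_N$. The block on the orthogonal complement is a perturbation, of norm at most $\tau/2$, of the restriction of $\LL-E$, and the latter has no spectrum in $[-\tau,\tau]$. Hence this block has an inverse of norm at most $2/\tau$, and its number $i_0$ of negative eigenvalues does not depend on $z$. Its Schur complement differs from $\Pi(\LL-E-Ef)\Pi-z$ in norm by at most
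\[
\tau\|f\|_\infty+\frac{2(E+\tau)^2\|f\|_\infty^2}\tau\lesssim w^2n_j^{17}+w\ell^4n_j^{-2}\lesssim w\ell^{-28}.
\]
By Lemma \ref{LemCluster}(iii), the matrix of $\Pi(\LL-E-Ef)\Pi$ is $sH$, up to $w$ times a negligible error. Since $s\ge w$, the total error is at most $\eta=sN^{-2}$ for large $\ell$. Additivity of inertia gives
\[
\#\{i:sx_i<z-\eta\}\le\#\{i:\lambda_i<E+z\}-i_0\le\#\{i:sx_i<z+\eta\}
\]
for all $|z|\le\tau/4$. The claim follows because $s\ell=o(\tau)$.
\end{proof}

\subsection{Spacings of a deformed GOE matrix}
For a symmetric $N\times N$ matrix $V$, let $m_V(z)=N^{-1}\tr(V-z)^{-1}$. We need the following result of Landon and Yau.

\begin{proposition}[\cite{LY}]\label{PropLY}
Let $R,b\ge1$, $0<q<1$, and $T=N^{-3/100}+N^{-19/20}$. There is a $c>0$ such that the following holds for all $N\ge N_0(R,b,q)$. Let $V$ be a deterministic symmetric matrix with $\|V\|_\infty\le N^b$. Suppose that its $i$-th eigenvalue satisfies $|v_i|\le R$ and that
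\begin{equation}\label{EqReg}
q\le\im m_V(x+\mathrm i\eta)\le1/q\quad\text{for }|x-v_i|\le N^{-1/100},\ N^{-1/25}\le\eta\le10.
\end{equation}
Then the eigenvalues $(x_l)$ of $e^{-T/2}V+(1-e^{-T})^{1/2}W$ can be coupled with the eigenvalues $(z_l)$ of a GOE matrix such that, with probability at least $1-N^{-c}$,
\[
|(x_{i+l+1}-x_{i+l})-\alpha(z_{i_*+l+1}-z_{i_*+l})|\le N^{-1-c}\qquad\text{for }0\le l\le2N^c.
\]
Here $i_*=\lfloor N/2\rfloor$, and $\alpha$ is deterministic with $1\lesssim\alpha\lesssim1$.
\end{proposition}

This is \cite[Theorem 4.2]{LY}, in the numbering of the arXiv version. In the notation used there, we take $E_0=v_i$, $(\ell,G)=(N^{-1/25},N^{-1/100})$, $t_0=N^{-3/100}$, $\omega'=1/2$, $k_0=i$ and $j_0=i_*$. The index $i$ is a bulk index in their sense. Indeed, free convolution with a semicircle law of variance at most $t_0$ moves quantiles by at most $2\sqrt{t_0}$, so the $i$-th classical location at time $t_0$ is $v_i+O(\sqrt{t_0})=v_i+o(G)$.

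We deduce a law of large numbers that requires no regularity of the deformation.

\begin{lemma}\label{LemRMT}
Let $R,b\ge1$, $0<\delta'<1/2$, and let $F$ be a regular statistic. There is a $c>0$ such that the following holds for all large $N$. Let $A$ be a deterministic symmetric matrix with $\|A\|_\infty\le N^b$ and at least $(1-\delta')N$ eigenvalues in $[-R,R]$. Let $(x_i)$ be the eigenvalues of $A+W$ and let $I=\{i:|x_i|\le R+3\}$. Then, with probability at least $1-N^{-c}$, we have $|I|\ge(1-\delta')N$ and
\[
\Big|\sum_{i\in I}\big(F_i(y)-\langle F\rangle\big)\Big|\le6\delta'N
\]
for every non-decreasing sequence $y$ with $\max_{i\in I}|y_i-x_i|\le N^{-2}$.
\end{lemma}

\begin{proof}
A GOE matrix has norm at most $3$ outside an event of exponentially small probability. This gives the bound on $|I|$. In distribution,
\[
A+W=e^{-T/2}V+(1-e^{-T})^{1/2}W_2,\qquad V=A'+W_1,\qquad A'=e^{T/2}A,
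\]
with independent GOE matrices $W_1$ and $W_2$.

We first show that most indices satisfy \eqref{EqReg}. Let $m(z)$ be the unique solution of $m=m_{A'}(z+m)$ in the upper half-plane. By \cite{Bi}, it is the Stieltjes transform of a density $p\le1/\pi$, and $p^3$ is Lipschitz with an absolute constant. We compare $m_V$ with $m$ by a standard argument, cf.\ \cite{HT}. Let $N^{-1/25}\le\eta=\im z\le10$, $\Gamma=(V-z)^{-1}$ and $\bar m=\E m_V(z)$. By Gaussian concentration, $m_V(z)-\bar m$ is sub-Gaussian on the scale $N^{-1}\eta^{-2}$. Gaussian integration by parts gives
\[
(A'-z-\bar m)\E\Gamma=1+\E\big[(m_V(z)-\bar m)\Gamma\big]+N^{-1}\E\Gamma^2.
\]
Hence $\bar m=m_{A'}(z+\bar m)+r$ with $|r|\le CN^{-1}\eta^{-4}$. Uniqueness yields $\bar m-r=m(z+r)$, and so $|\bar m-m(z)|\le CN^{-1}\eta^{-6}$. By a union bound over a net, with probability at least $1-1/N$ we have $\|W_1\|_\infty\le3$ and
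\begin{equation}\label{EqLocal}
|m_V(z)-m(z)|\le N^{-1/2}\quad\text{for }|\operatorname{Re}z|\le R+5,\ N^{-1/25}\le\im z\le10.
\end{equation}
We condition on such a $V$.

Let $p_0=\delta'/(14R+63)$, and call $i$ \emph{good} if $|v_i|\le R+4$ and $p(v_i)\ge p_0$. In this case $p\ge p_0/2$ on an interval of fixed length around $v_i$. By \eqref{EqLocal}, \eqref{EqReg} then holds with $q$ depending only on $p_0$. If instead $|x|\le R+4$ and $p(x)<p_0$, then $\im m(x+\mathrm i\eta)\le\pi p_0+C\eta^{1/3}$. For $\eta=N^{-1/25}$, the number of $v_i$ within $\eta$ of such an $x$ is thus at most
\[
2N\eta\im m_V(x+\mathrm i\eta)\le7p_0N\eta.
\]
The set of these $x$ is covered by at most $(2R+9)/\eta$ such neighbourhoods, so it contains at most $\delta'N$ of the $v_i$. At most $\delta'N$ of the $v_i$ lie outside $[-R-4,R+4]$. Hence all but $2\delta'N$ indices are good.

Next, we consider a window of a GOE spectrum $(z_l)$. Let $c$ be as in Proposition \ref{PropLY}, where we may assume $c<1/2$, and let $L=\lfloor N^c\rfloor$. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ that equals one on $[0,1]$ and vanishes on $[2,\infty)$. Put
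\[
\Psi_1=\frac1L\sum_{l=0}^{L-1}F_{i_*+l}(z),\qquad\Psi_2=\frac1L\sum_{l=0}^{L+k}\zeta\big(N^{1+c/2}(z_{i_*+l+1}-z_{i_*+l})\big).
\]
By \eqref{EqSine}, $\E\Psi_1\to\langle F\rangle$ and $\E\Psi_2\to0$. For the variances, we use the convexity of the logarithmic interaction, as in \cite{ESY}. The vector $z$ has density proportional to $e^{-U}$ on the convex set $\{z_1<\dots<z_N\}$, where
\[
U(z)=\frac N4\sum_lz_l^2-\sum_{l<l'}\log(z_{l'}-z_l).
\]
Since $F$ is regular, the Cauchy-Schwarz inequality gives, for $\Psi\in\{\Psi_1,\Psi_2\}$ and all $v\in\mathbb R^N$,
\[
\langle\nabla\Psi,v\rangle^2\lesssim\frac1L\sum_l\frac{(v_{l+1}-v_l)^2}{(z_{l+1}-z_l)^2}\le\frac1L\langle v,\nabla^2U\,v\rangle.
\]
The Brascamp-Lieb inequality $\operatorname{Var}\Psi\le\E\langle\nabla\Psi,(\nabla^2U)^{-1}\nabla\Psi\rangle$, see \cite{BL}, now yields $\operatorname{Var}\Psi\lesssim1/L$. Thus $|\Psi_1-\langle F\rangle|\le\delta'/4$ and $2k\Psi_2\le\delta'/4$ with probability $1-O(N^{-c})$.

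We transfer this to a good index $i$ by Proposition \ref{PropLY}. If $k$ consecutive spacings exceed $N^{-1-c/2}$, then changing them by $O(N^{-1-c})$ changes $F$ by $O(N^{-c/2})$. Every smaller spacing affects at most $k$ terms. Since $F$ is scale invariant, we conclude that, with probability $1-O(N^{-c})$,
\begin{equation}\label{EqWindow}
\Big|\frac1L\sum_{l=0}^{L-1}F_{i+l}(y)-\langle F\rangle\Big|\le\delta'
\end{equation}
for all $y$ that are within $N^{-2}$ of $x$ on $\{i,\dots,i+L+k\}$. By Markov's inequality, with probability $1-O(N^{-c/2})$ this fails for at most $N^{1-c/2}$ good indices. Replacing each $F_i(y)$ by the average in \eqref{EqWindow} changes the sum over the interval $I$ by $O(L)$. Hence
\[
\Big|\sum_{i\in I}\big(F_i(y)-\langle F\rangle\big)\Big|\le\delta'N+2(2\delta'N+N^{1-c/2})+O(L)\le6\delta'N,
\]
and the claim follows after decreasing $c$.
\end{proof}

\subsection{End of proof of Theorem \ref{ThmCluster}}
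Let $\mathcal A_{a,\ell}\in\mathcal F$ be the event that (i) and (ii) of Lemma \ref{LemCluster} hold. We condition on $\mathcal F$ and work on this event, with $\ell$ large. Then $\ell\le N\le2\ell+1$, and $Q$ is a centered Gaussian matrix.

Write $(h_1(x),\dots,h_N(x))=Y(x)^TJ$. For a symmetric $N\times N$ matrix $B$, let $\tilde B=JBJ^T$ and $f=f_{\tilde B}$. By (ii), we have $\|B\|_2/2\le\|\tilde B\|_2\le2\|B\|_2$. The function $f$ is even, and Bernstein's inequality gives
\[
\|f\|_\infty\le C\ell\|B\|_2,\qquad\|\nabla f\|_\infty\le C\ell^2\|B\|_2.
\]
The cells have equal areas and diameters at most $Cn_j^{-1/4}\le C\ell^{-4}$. Therefore
\[
\operatorname{Var}\tr(QB)=\frac1{n_j}\sum_{x\in X_j}\Big(\int\beta_{j,x}f\,d\sigma\Big)^2=\int f^2\,d\sigma+O(\ell^{-1})\|B\|_2^2,
\]
with an absolute implied constant. Lemma \ref{LemProd} now gives
\begin{equation}\label{EqCov}
\tfrac1{32}\|B\|_2^2\le\operatorname{Var}\tr(QB)\le C\ell\|B\|_2^2.
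\end{equation}
Since $\operatorname{Var}\tr(WB)=2\|B\|_2^2/N$, the covariance of $8Q/\sqrt N$ dominates that of $W$. Hence the matrix $H$ in \eqref{EqH} has the same law as $D+A_0+W$, where $A_0$ is a centered Gaussian symmetric matrix independent of $W$.

We check that Lemma \ref{LemRMT} applies to $A=D+A_0$. By Jensen's inequality and (ii),
\[
\E\|A_0\|_2^2\le\frac{64}N\E\|Q\|_2^2\le\frac{64}N\sup_x\Big(\sum_{i\le N}h_i(x)^2\Big)^2\le CN.
\]
By \eqref{EqCov}, the covariance operator of $A_0$ has norm at most $C$. Gaussian concentration thus gives $\|A_0\|_2^2\le CN$ with probability at least $1-e^{-N}$. In this case, all but $\delta N$ singular values of $A_0$ are at most $\sqrt{C/\delta}$. By (i) and $s\ge w$, all but $C\delta N$ singular values of $D$ are at most one. By Weyl's inequality for singular values, all but $C\delta N$ eigenvalues of $A$ lie in $[-R,R]$, where $R=1+\sqrt{C/\delta}$. Moreover, $\|A\|_\infty\le n_j^{12}+C\sqrt N\le N^b$ by \eqref{EqAdm}, with $b$ depending only on $K$.

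Let $\mathcal B_{a,\ell}$ be the event that $\mathcal A_{a,\ell}$ holds, but the conclusion of Lemma \ref{LemRMT}, with $\delta'=C\delta$, fails for the eigenvalues of $H$. We have shown that $\mathbb P(\mathcal B_{a,\ell})\lesssim\ell^{-c}$ for some $c>0$. Hence the sum of $\ell^{-1}\mathbf 1_{\mathcal B_{a,\ell}}$ over all admissible pairs has finite expectation. By Kronecker's lemma, the set of $\ell$ for which some $\mathcal B_{a,\ell}$ occurs almost surely has density zero.

Take an admissible pair with $\ell$ outside this set, and so large that Lemmas \ref{LemCluster} and \ref{LemTransfer} apply. Then $y_i=(\lambda_{i_0+i}-E)/s$ is within $N^{-2}$ of $x_i$ on the interval $I$ from Lemma \ref{LemRMT}, and $F_i(y)=F_{i_0+i}(\lambda)$. We also have $|\lambda_{i_0+i}-E|\le(R+4)s\le\ell^{-3}$ for $i\in I$, and $N\ge(1-C\delta)(2\ell+1)$. Thus $I_{a,\ell}=i_0+I$ has the required properties. \qed

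\end{document}
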